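\documentclass[10pt]{amsart}
\usepackage{amsfonts,amssymb,mathrsfs}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cA}{\mathscr A}
\newcommand{\cC}{\mathscr C}
\newcommand{\cE}{\mathscr E}
\newcommand{\cF}{\mathscr F}
\newcommand{\cG}{\mathscr G}
\newcommand{\cO}{\mathscr O}
\newcommand{\cR}{\mathscr R}
\newcommand{\cS}{\mathscr S}
\newcommand{\cU}{\mathscr U}
\newcommand{\cX}{\mathscr X}
\newcommand{\cY}{\mathscr Y}
\newcommand{\ov}{\overline}
\newcommand{\Db}{\mathrm D^{\mathrm b}}
\newcommand{\RG}{\mathrm R\Gamma}
\newcommand{\prim}{\mathrm{prim}}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Gr}{Gr}
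\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Sing}{Sing}

\newtheorem{lemm}{Lemma}[section]
\newtheorem{theo}[lemm]{Theorem}
\newtheorem{prop}[lemm]{Proposition}
\theoremstyle{definition}
\newtheorem{rema}[lemm]{Remark}
\newtheorem{exam}[lemm]{Example}
\numberwithin{equation}{section}

\title[The Fano component of an antisymplectic involution]{A Torelli theorem and a K3 category for the Fano component of an antisymplectic involution}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a hyper-K\"ahler manifold of $\mathrm{K3}^{[n]}$-type with an ample class of square $2$ and divisibility $2$. Flapan, Macr\`i, O'Grady and Sacc\`a showed that one component $F$ of the fixed locus of the associated involution is a Fano manifold of index $3$. We prove, for every $n$ and every $X$, that $F$ determines the polarized manifold $X$. For general $X$ we also prove that the derived category of $F$ contains a K3 category, that $X$ is a moduli space of objects in this category, and that all small deformations of $F$ come from deformations of $X$.
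\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The derived category of a cubic fourfold contains a K3 category \cite{Kuz}, and the classical hyper-K\"ahler (HK) manifolds attached to the cubic are moduli spaces of objects in it \cite{LPZ}. In \cite{FMOS1,FMOS2}, Flapan, Macr\`i, O'Grady and Sacc\`a went in the opposite direction. From a suitably polarized HK manifold they obtained a Fano manifold of index $3$, in every dimension divisible by $4$. They expected the Hodge structures and the derived categories of the two manifolds to be closely related. In this paper we establish such relations and use them to invert the construction.

\begin{exam}\label{ex:cubic}
In the lowest dimension the HK manifold is the eightfold of twisted cubics \cite{LLSvS} on a cubic fourfold $W$ containing no plane, and the Fano manifold is $W$ itself \cite[Example~1.1]{FMOS2}. So here the Fano manifold determines the HK manifold. Moreover $\Db(W)=\langle\cA,\cO,\cO(1),\cO(2)\rangle$ for a K3 category $\cA$, and the eightfold is a moduli space of objects in $\cA$.
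\end{exam}

\subsection{Antisymplectic involutions}

Let $X$ be a HK manifold of $\mathrm{K3}^{[n]}$-type, and let $\lambda=c_1(L)$ be an ample class of square $2$ and divisibility $2$ for the Beauville--Bogomolov--Fujiki form. Then $n=4k$. Such pairs $(X,\lambda)$ form a smooth connected moduli stack of dimension $20$, see \cite[\S1.3]{FMOS1}.

There is a unique involution $\tau$ of $X$ whose invariant lattice in $H^2(X,\ZZ)$ is $\ZZ\lambda$. Lift it to $L$ so that it acts trivially on $H^0(X,L)$. The fixed locus has two components $\Fix(\tau)_\pm$, labelled by the sign of the action on the fibers of $L$. We write
\[
F=F(X,\lambda):=\Fix(\tau)_-,\qquad \cO_F(1):=L|_F .
\]
The main theorem of \cite{FMOS2} says that $F$ is a Fano manifold of dimension $n$, with $\omega_F\cong\cO_F(-3)$.

\subsection{The Torelli theorem}

Our first main result holds with no generality assumption.

\begin{theo}\label{thm:torelli}
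Let $(X,\lambda)$ and $(X',\lambda')$ be polarized HK manifolds of $\mathrm{K3}^{[n]}$-type, with polarizations of square $2$ and divisibility $2$. Then $F(X,\lambda)\cong F(X',\lambda')$ if and only if $(X,\lambda)\cong(X',\lambda')$.
\end{theo}

For $n=4$ this is Example~\ref{ex:cubic}. For $n\ge8$ we recover $X$ from the Hodge structure on $H^4(F,\ZZ)$, together with the classes $c_1(F)^2$ and $c_2(F)$. In particular we embed $H^2(X,\ZZ)_{\prim}(-1)$ as a primitive Hodge substructure of $H^4(F,\ZZ)$ modulo torsion (Proposition~\ref{prop:hodge}). For $n=8$, Zuliani \cite{Zul} computed the Hodge numbers of $F$ and asked whether a Torelli theorem holds.

\subsection{The K3 category}

By a \emph{K3 category} we mean an admissible subcategory with Serre functor $[2]$ which deforms, through such subcategories, to the derived category of a K3 surface. By a \emph{moduli space of objects} in it we mean a smooth projective variety which is an open subspace of the algebraic space of simple universally gluable objects, and such that $\Ext^{\le0}(E,E')=0$ for distinct points $E,E'$.

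\begin{theo}\label{thm:category}
Let $n\ge8$. For $(X,\lambda)$ in a dense Zariski open subset of the moduli space, the following hold.
\begin{enumerate}[{\rm(a)}]
\item There are a K3 category $\cA$ and a semiorthogonal decomposition
\begin{equation}\label{eq:sod}
\Db(F)=\langle\,\cC,\ \cA,\ \cO_F,\ \cA(1),\ \cO_F(1),\ \cA(2),\ \cO_F(2)\,\rangle .
\end{equation}
\item $X$ is a moduli space of objects $\cE_x$ in $\cA$. If $x\in F$, then $\cE_x[2]$ is the image of the skyscraper sheaf $\cO_x$ under the right adjoint of $\cA\subset\Db(F)$. If $x\notin F$, then $\cE_x[1]$ is a simple vector bundle of rank $2n-2$ on $F$.
\item $H^0(F,T_F)=0$, and the natural map $\Def(X,\lambda)\to\Def(F)$ is an isomorphism.
\end{enumerate}
\end{theo}

By the two theorems, the moduli space of the pairs $(X,\lambda)$ is birational to an irreducible component of the moduli space of Fano $n$-folds.

For $n=8$, Flapan, Macr\`i, O'Grady and Sacc\`a conjectured a decomposition of $\Db(F)$ into three line bundles, three copies of a K3 category having $X$ as a moduli space of stable objects, and the derived category of a HK fourfold; see \cite[\S1.3]{Zul}. For general $X$, Theorem~\ref{thm:category} produces the line bundles and the three K3 categories, and it does so in every dimension. It does not give the whole conjecture: we do not identify $\cC$, and we do not construct stability conditions on $\cA$. We also do not know whether Theorem~\ref{thm:category} holds for every $X$.

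\subsection{Ideas from the proofs}

We use the degeneration of \cite{FMOS1}, in which $F$ specializes to a contraction of a smooth variety $\Sigma$. The variety $\Sigma$ is obtained by flips from the blow-up of $\PP^n$ along a K3 surface $S$ of genus $n$. Aravena \cite{Ara} studied these flips and used them to embed $\Db(S)$ in the derived categories of Fano or weak Fano models of the blow-up. Those models are not deformation equivalent to $F$.

In Section~\ref{sec:special} we show that the universal family on $\Sigma$ defines a fully faithful functor from $\Db(S)$. On the blow-up this is a mutation argument, modelled on Kuznetsov's treatment of nodal cubics \cite{Kuz}. We carry it across the flips by comparing weights, in the manner of \cite{Tha,HL}.

Degenerating $F$ was proposed in \cite{Zul} as an approach to the conjecture. The difficulty is that the universal family does not descend to the singular limit. The obstruction is a spherical bundle $A$ on $S$. In Section~\ref{sec:smoothing} we choose $S$ and a derived equivalence so that $A$ becomes $\cO_C(-1)$ for a $(-2)$-curve $C$, and we deform the surface so that $C$ disappears. The derived category of a nearby surface is generated by line bundles which are trivial on $C$. Their images do descend, so semicontinuity applies. In Section~\ref{sec:category} we pass from these examples to general $X$ by deformation theory, following the strategy of \cite{AT}.

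For Theorem~\ref{thm:torelli}, proved in Section~\ref{sec:torelli}, we must also control the integral structure of $H^4(F)$. We do this with cycles built from secant spaces of $S$.

From now on $n=4k\ge8$, and functors between derived categories are derived.

\section{The special fiber}\label{sec:special}

\subsection{Moduli spaces on a K3 surface of genus $n$}\label{sec:recall}

Let $S$ be a K3 surface with $\Pic(S)=\ZZ h$, where $h$ is ample and $h^2=2n-2$. We identify its Mukai lattice $\Lambda$ with its topological K-group. Set
\[
v=(0,h,1-n),\quad \lambda=(2,-h,2k-1),\quad \delta=(2,-h,2k),\quad \alpha=\tfrac12(v+\lambda)=(1,0,-k).
\]
The vectors $v,\lambda,\delta$ are pairwise orthogonal, of squares $2n-2$, $2$, $-2$. The lattice $K:=\ZZ\alpha\oplus\ZZ\lambda$ has discriminant $n-1$, and the algebraic part of $\Lambda$ is $K\oplus\ZZ\delta$. We put $\Lambda_0:=K^\perp$, so that $\Lambda_0\otimes\QQ=\QQ\delta\oplus H^2(S,\QQ)_\prim$.

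Given a family $U\in\Db(S\times T)$ and an object or K-class $x$ on $S$, we write
\[
V(x):=p_{T*}(x^\vee\otimes U),\qquad \theta(x):=-c_1(V(x)).
\]
On a moduli space with Mukai vector $v$, the map $\theta$ is Mukai's isometry $v^\perp\to H^2$. We denote by $L$ the line bundle of class $\theta(\lambda)$.

The duality $D:=\mathscr Hom(-,\cO_S(-h))[1]$ acts as $-1$ on $\langle\lambda,\delta\rangle$ and as $+1$ on the orthogonal complement. For $\epsilon>0$, let $\sigma_\epsilon$ be the geometric stability condition defined by $\exp(-h/2+i\omega)$, where $\omega$ is the positive multiple of $h$ with $\omega^2=\frac12+\epsilon$. Its central charge satisfies
\begin{equation}\label{eq:charge}
2\operatorname{Re}Z_\epsilon(x)=(x,\lambda)+\epsilon\rk(x),
\end{equation}
and $\operatorname{Im}Z_\epsilon(x)$ is a positive constant times $(x,v)$. For algebraic $x$ we have $(x,v)\in(n-1)\ZZ$. The functor $D$ preserves $\sigma_\epsilon$-stability.

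We recall the following facts on the moduli spaces $M_{\sigma_\epsilon}(v)$ from \cite[\S\S3--5]{FMOS1}; see also \cite{Ara}.

\begin{enumerate}[(A)]
\item For $\epsilon\gg0$ the moduli space is the relative compactified Jacobian of degree $0$ over $|h|$. As $\epsilon$ decreases it undergoes Mukai flops. These come from the decompositions $v=a+Da$ with $(a,v)=n-1$ and $a^2\ge-2$. Explicitly,
\[
a=\tfrac12(v-d\lambda+e\delta),\qquad 0<d<e,\quad d\text{ odd},\quad e\text{ even},\quad e^2-d^2\le n+3,
\]
and the wall is at $\epsilon=d/(e-d)$. The flop replaces the spaces $\PP\Ext^1(E',E)$, for $E\in M(a)$ and $E'\in M(Da)$, by their duals.

\item On each model $D$ induces an antisymplectic involution, with two fixed components. For $\epsilon\gg0$ these are the zero section and the closure of the locus of nonzero $2$-torsion points.

The first wall has $(d,e)=(2k+1,2k+2)$ and $a=v(\cO_S)$. It replaces the zero section by $\PP:=\PP\Ext^2(\cO_S,\cO_S(-h))=|h|^\vee$. The second wall has $(d,e)=(2k-1,2k)$ and $a=v(I_z)$ for $z\in S$. It replaces $\PP$ by $\Sigma_1:=\Bl_S\PP$. Apart from the zero section, no fixed component is contained in the center of a flop.

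We denote by $M$ the last model and by $\tau$ its involution. We denote by $\Sigma\subset M$ the proper transform of $\PP$, and by $\Omega$ the other fixed component.

\item Let $A$ be the stable vector bundle with $v(A)=\delta$. It is a Lazarsfeld--Mukai bundle, with $H^0(A)=H^1(A)=0$, $h^0(A^\vee)=2k+2$ and $DA\cong A[1]$.

On $M$ the line bundle $L$ is big and nef. It defines a contraction $\varphi\colon M\to\ov M$ of an irreducible divisor $\Delta$ of class $\theta(\delta)$, the determinantal divisor of $V(A)$. The locus $\Delta_m$ where $\dim\Hom(A,E)=m$ is a $\Gr(m,2m)$-bundle over a symplectic manifold of dimension $2n-2m^2$. Each Grassmannian parametrizes the extensions $A^{\oplus m}\to E\to E'$ with $E'$ fixed. These Grassmannians are the reduced fibers of $\varphi$.
\end{enumerate}

\subsection{The flips}

Let $H$ be the hyperplane class of $\PP$, and let $\Gamma\subset\Sigma_1$ be the exceptional divisor. Attach to the wall $(d,e)$ the integers $p,q$ defined by
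\[
4p=n+7+(e+1)^2-(d+3)^2,\qquad 4q=n+7+(e-1)^2-(d-3)^2 .
\]
Then $(p,q)=(0,n+1)$ at the first wall, $(p,q)=(1,n-2)$ at the second, and $p\ge2$ at all later walls. Since $e-1\ge d$ and $k\ge2$, we always have
\begin{equation}\label{eq:q}
q\ \ge\ k+\tfrac12(3d-1)\ \ge\ \tfrac32(d+1).
\end{equation}

The next lemma is essentially contained in \cite{Ara}.

\begin{lemm}\label{lem:flips}
At a wall other than the first, the transform of $\PP$ either does not meet the center of the flop, or undergoes a standard flip which replaces a $\PP^{p-1}$-bundle over $M(a)$ by a $\PP^{q-1}$-bundle. On $\PP^{q-1}$ the classes $\theta(\lambda)$ and $\theta(\delta)$ have degrees $d$ and $e$. Moreover $\Pic(\Sigma)=\ZZ H\oplus\ZZ\Gamma$, and
\begin{equation}\label{eq:classes}
\theta(\lambda)=(2k+1)H-(2k-1)\Gamma,\qquad \theta(\delta)=(2k+2)H-2k\Gamma,\qquad K_\Sigma=\theta(\delta-3\lambda).
\end{equation}
\end{lemm}

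\begin{proof}
The class $\theta(x)$ has degree $(x,a)$ on the spaces $\PP\Ext^1(E',E)$, and degree $-(x,a)$ on their duals. This gives the stated degrees. Applied to the first two walls, it gives \eqref{eq:classes} on $\Sigma_1$.

We now treat the later walls by induction. By \cite[Proposition~5.2]{FMOS1}, a fixed component is flipped along the projectivization of an eigenbundle of the involution on
\[
\Ext^1(DE,E)=H^0(E\otimes E(h)),\qquad E\in M(a),
\]
and the normal bundle has the rank of the other eigenbundle. Up to sign, this involution exchanges the two factors \cite[\S4]{Ara}. The space has dimension $(a,Da)=p+q$, and the other $\Ext$ groups vanish. So the trace of the exchange is computed by the Adams operation $\psi^2$, and equals
\[
\chi(\psi^2(E)(h))=(\delta-3\lambda,a)=3d-e=q-p .
\]
Thus the eigenbundles have ranks $p$ and $q$. Both are at least $2$, so the flip is small and \eqref{eq:classes} persists.

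Finally, on a line in the center of the flip the canonical class has degree $(\delta-3\lambda,a)=q-p\ne0$. This forces the center to be the $\PP^{p-1}$-bundle.
\end{proof}

Let $\Sigma^-\dashrightarrow\Sigma^+$ be one of these flips, and let $\Xi$ be the exceptional divisor of the common blow-up. The fibers of $\Xi\to M(a)$ are $\PP^{p-1}\times\PP^{q-1}$, and on them $\cO(\Xi)=\cO(-1,-1)$. Let $U^-$ be a universal family on $\Sigma^-$. Up to a twist, its restriction to $\PP^{p-1}$ is an extension of $DE$ by $E\boxtimes\cO(1)$. As usual, an elementary modification along $\Xi$ gives a triangle
\begin{equation}\label{eq:modification}
U^-\to U^\sharp\to Q
\end{equation}
with the following properties.
\begin{itemize}
\item $Q$ is pushed forward from $\Xi$, and on each fiber it has the form $E\boxtimes\cO(*,-1)$.
\item On $\PP^{q-1}$, the family $U^\sharp$ is the universal extension of $E\boxtimes\cO(-1)$ by $DE$.
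\end{itemize}
Thus $U^\sharp$, twisted by a multiple of $\Xi$, is the pull-back of a universal family on $\Sigma^+$.

On $S\times\PP$ we have the universal extension $\cO_S(-h)\boxtimes\cO(H)[1]\to U_0\to\cO$. At the second wall the quotient objects $DI_z$ have $\mathscr H^{-1}=\cO_S(-h)$ and $\mathscr H^0=\cO_z$. The map from $U_0$ to this family of quotients is surjective on both cohomology sheaves. Its fiber $U_1=U_0^\sharp(-\Gamma)$ is therefore a universal family on $\Sigma_1$ which fits in a triangle
\begin{equation}\label{eq:U1}
\cO_S(-h)\boxtimes R\,[1]\to U_1\to I_\Gamma,\qquad R:=\cO(H-\Gamma).
\end{equation}
Here $\Gamma$ is embedded in $S\times\Sigma_1$ as the graph of $\Gamma\to S$.

All the objects parametrized by $\Sigma_1$ are simple and self-dual, so $DU_1$ and $U_1$ differ by a line bundle. Comparing cohomology sheaves away from the graph gives $DU_1\cong U_1\otimes R^{-1}$. By \eqref{eq:classes}, the family $U:=U_1(-(k+1)H+k\Gamma)$ satisfies
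\[
DU\cong U\otimes L .
\]
It has a counterpart with the same property on $\PP$ and on each later model. We call these families \emph{normalized}, and use them for the rest of this section. Serre duality on $S$ gives
\begin{equation}\label{eq:selfdual}
V(x)^\vee\cong V(Dx)\otimes L\,[2].
\end{equation}
The space $\delta^\perp\otimes\QQ$ is spanned by $\lambda$ and the $D$-invariant classes. So \eqref{eq:selfdual} implies that, on $\Sigma$,
\begin{equation}\label{eq:c1}
\theta(x)\in\QQ\,c_1(L)\ \text{ for }x\in\delta^\perp,\qquad \theta(x)=0\ \text{ for }x\in H^2(S)_\prim .
\end{equation}

\subsection{The universal functor}

Fix $r\in\{1,2\}$, objects $x_1,\dots,x_r\in\Db(S)$ and an integer $j$. On each model consider
\[
\cG:=V(x_1)\otimes\dots\otimes V(x_r)\otimes L^j .
\]
On a space $\PP^{q-1}$ created at the wall $(d,e)$, the normalized family is an extension of $E\boxtimes\cO(u)$ by $DE\boxtimes\cO(u+1)$. The normalization forces $u=-(d+1)/2$. So the restriction of $\cG$ to $\PP^{q-1}$ is an iterated extension of shifts of line bundles $\cO(i)$, with
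\[
w\le i\le w+r,\qquad w:=jd-\tfrac r2(d+1).
\]

\begin{lemm}\label{lem:window}
If $-q<w$ and $w+r<p$, then $\RG(\Sigma^-,\cG^-)\cong\RG(\Sigma^+,\cG^+)$.
\end{lemm}

\begin{proof}
Pulling back to the common blow-up does not change cohomology. A complex on $\Xi$ is acyclic if, on each fiber, it is built from line bundles $\cO(i,i')$ with $-p<i<0$ or $-q<i'<0$.

Apply \eqref{eq:modification} to one tensor factor of $\cG^-$ at a time, and call the result $\cG^\sharp$. The cones have second degree in $[-r,-1]$. They are acyclic because $q\ge3$.

The second degrees of $\cG^\sharp|_\Xi$ lie in $[-r,0]$. Comparing with those of $\cG^+$ gives $\cG^+=\cG^\sharp(c\,\Xi)$, where $c=-(w+r)$.

Suppose $c\ge0$. The complexes $\cG^\sharp(i\Xi)|_\Xi$ for $1\le i\le c$ have second degree in $[w,-1]$, so they are acyclic. Suppose $c<0$. The complexes $\cG^+(i\Xi)|_\Xi$ for $1\le i\le-c$ have first degree $-i>-p$, so they are acyclic too.
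\end{proof}

\begin{prop}\label{prop:special}
The functor $V\colon\Db(S)^{\mathrm{op}}\to\Db(\Sigma)$ is fully faithful. For all $x,y\in\Db(S)$, the complexes
\begin{equation}\label{eq:acyclic}
V(x),\qquad V(x)\otimes L^{-1},\qquad V(x)^\vee\otimes L^{-1},\qquad V(x)^\vee\otimes V(y)\otimes L^{-1}
\end{equation}
have no cohomology.
\end{prop}

\begin{proof}
By \eqref{eq:selfdual}, the complexes \eqref{eq:acyclic} are shifts of complexes $\cG$ with $(r,j)=(1,0)$, $(1,-1)$ or $(2,0)$. The corresponding values of $w$ are $-(d+1)/2$, $-(3d+1)/2$ and $-(d+1)$. In each case $w+r\le0$, and $-q<w$ by \eqref{eq:q}. Lemma~\ref{lem:window} therefore reduces the vanishing to $\PP$. There $d=2k+1$, so $-n-1<w$ and $w+r<0$, and $\cG$ is acyclic.

The complex $V(x)^\vee\otimes V(y)$ corresponds to $(r,j)=(2,1)$, with $w=-1$. Lemma~\ref{lem:window} applies to it at all walls after the second. The criterion of \cite{BO} for full faithfulness involves only the dimensions of the $\Ext$ groups between images of points. So it is enough to prove that the Fourier--Mukai functor $\Phi\colon\Db(S)\to\Db(\Sigma_1)$ with kernel $U_1$ is fully faithful.

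Let $\iota(x)$ be the pull-back of $x$ to $\Gamma$, pushed forward to $\Sigma_1$. By Orlov's blow-up formula, $\iota$ is fully faithful and $\RHom(\iota(x),\cO)=0$. The kernel $I_\Gamma$ defines the functor $\Phi'$ which sends $x$ to the fiber of the evaluation map $\RG(S,x)\otimes\cO\to\iota(x)$. Up to shift, this is the mutation of $\iota$ through $\cO$. Hence $\Phi'$ is fully faithful, and $\RG(\Phi'(x))=0$. By \eqref{eq:U1} there is a triangle
\[
\RG(S,x(-h))\otimes R\,[1]\to\Phi(x)\to\Phi'(x).
\]

We have $\RHom(R,\cO)=\RG(\PP,\cO(-1))=0$. Also $\RHom(R,\iota(x))=0$, because $R^{-1}$ has degree $-1$ on the fibers of $\Gamma\to S$. Hence $\RHom(R,\Phi'(x))=0$.

Next, $\RG(R)=\RG(\PP,I_S(1))=0$, so $\RG(\Phi(x))=0$ for all $x$. Since $DU_1\cong U_1\otimes R^{-1}$, the complex $\Phi(x)^\vee\otimes R$ lies in the image of $\Phi$. Hence $\RHom(\Phi(x),R)=0$.

These two vanishings give
\[
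\RHom(\Phi x,\Phi y)\cong\RHom(\Phi x,\Phi'y)\cong\RHom(\Phi'x,\Phi'y)\cong\RHom(x,y).\qedhere
\]
\end{proof}

\subsection{The contraction}

Consider a deformation $\cX\to B$ of $(M,L)$ over a small pointed curve, along which $\delta$ does not remain a Hodge class. By Kawamata--Viehweg vanishing, $L$ defines a contraction $\varphi\colon\cX\to\ov\cX$, where $\ov\cX$ is flat over $B$ with central fiber $\ov M$. The curves contracted in $M$ have class proportional to $\delta$, so they do not deform. Hence $L$ is ample on $X_t$ for $t\ne0$.

Let $F_t\subset X_t$ be the negative fixed component. Let $\cY\subset\ov\cX$ be the closure of $\bigcup_{t\neq0}F_t$.

\begin{prop}\label{prop:contraction}
The following hold.
\begin{enumerate}[{\rm(a)}]
\item $\Sigma\not\subset\Delta$, and the support of $\cY_0$ is $\varphi(\Sigma)$. The map $\cY\to B$ is smooth along $\Sigma\setminus\Delta$.
\item $\dim\varphi(\Sigma\cap\Delta)\le n-4$.
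\item There is a $B$-flat coherent sheaf $\cR$ on $\ov\cX$ with $\cR_t=\cO_{F_t}$ for $t\ne0$ and $\cR_0=R\varphi_*\cO_\Sigma$.
\end{enumerate}
\end{prop}

\begin{proof}
(a) By \cite[Proposition~2.1 and Corollary~2.2]{FMOS1}, the involution $\ov\tau$ of $\ov M$ extends to $\ov\cX$. It is antisymplectic on each stratum $\varphi(\Delta_m)$, so its fixed locus there has dimension at most $n-m^2$. Hence an $n$-dimensional component of $\Fix(\ov\tau)$ meets the smooth locus of $\ov M$, and it is $\varphi(\Sigma)$ or $\varphi(\Omega)$.

The two fixed components of $X_t$ have limits of pure dimension $n$. These limits are disjoint, because the signs of the action on $L$ are different. So they are $\varphi(\Sigma)$ and $\varphi(\Omega)$ in some order, and $\Sigma\not\subset\Delta$.

The linearization acts trivially on $H^0(M,L)\neq0$. On a smooth Jacobian in the first model, $L$ is twice a principal polarization, and its sections all lie in one eigenspace and have no common zero; see \cite[\S3.3]{FMOS2}. So the action on $L$ is trivial at the $2$-torsion points. Thus $\Omega$ is the positive component. Smoothness holds because the fixed locus of an involution of a smooth family is smooth over the base.

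(b) By the bound above, it suffices to show that $\Sigma\cap\Delta_1=\emptyset$. At a point $[\psi]\in\PP$, with $\psi\in H^0(\cO_S(h))^\vee$, the complex $V(A)$ is the map
\[
H^0(A^\vee)\to H^0(A^\vee)^\vee
\]
given by the skew form $\psi(s\wedge s')$. Its determinant is the square of a Pfaffian. So $\Delta|_\Sigma=2\Delta'+c\,\Gamma$ for a divisor $\Delta'$, and $c$ is even by \eqref{eq:classes}. Thus $\Delta|_\Sigma$ is nowhere reduced.

Suppose that $E\in\Sigma\cap\Delta_1$. Then $\Delta$ is smooth at $E$. Choose a local equation $f$ of $\Delta$ which is an eigenvector of $\tau$. It is invariant, because $\Sigma\not\subset\Delta$. So $df$ is nonzero on the invariant subspace $T_E\Sigma$, and $\Delta|_\Sigma$ is reduced at $E$. This is a contradiction.

(c) By \eqref{eq:classes} we have $K_\Sigma=-3L+\Delta|_\Sigma$, where $\Delta|_\Sigma$ is effective and exceptional. So the normalization of $\varphi(\Sigma)$ has canonical Gorenstein singularities. They are rational and Cohen--Macaulay. Let $J$ be the inclusion of $\ov\cX\setminus\Sing\ov M$ in $\ov\cX$. By (b),
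\[
J_*\cO_{\Sigma\setminus\Delta}=R\varphi_*\cO_\Sigma,\qquad R^1J_*\cO_{\Sigma\setminus\Delta}=0 .
\]

Put $\cY^\circ:=\cY\setminus\Sing\ov M$ and $\cR:=J_*\cO_{\cY^\circ}$. The variety $\cY^\circ$ is smooth, and its complement in $\cY$ has codimension at least $5$. So $\cR$ and $R^1J_*\cO_{\cY^\circ}$ are coherent, by Grothendieck's finiteness theorem \cite[Expos\'e~VIII]{SGA2}.

Let $t$ be a local parameter on $B$, and apply $J_*$ to
\[
0\to\cO_{\cY^\circ}\xrightarrow{\,t\,}\cO_{\cY^\circ}\to\cO_{\Sigma\setminus\Delta}\to0 .
\]
Multiplication by $t$ is surjective on $R^1J_*\cO_{\cY^\circ}$. This sheaf is supported over $0$, so it vanishes by Nakayama's lemma. Therefore $\cR/t\cR=J_*\cO_{\Sigma\setminus\Delta}$.
\end{proof}

\subsection{Cycles from secant spaces}

The next result will be used only in Section~\ref{sec:torelli}.

\begin{prop}\label{prop:cycles}
For every $z\in\delta^\perp\subset\Lambda$ there is a class $\zeta\in H_4(\Sigma\setminus\Delta,\ZZ)$ such that
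\[
\int_\zeta c_2(V(x))=(x,z)\qquad\text{for all }x\in\Lambda_0 .
\]
\end{prop}

\begin{proof}
Let $W\in S^{[k+1]}$. The sheaf $I_W$ has Mukai vector $\alpha$, with $(\alpha,v)=n-1$, and it has no subobject of phase $1$. So it is $\sigma_\epsilon$-stable for all $\epsilon$. By \eqref{eq:charge} its phase is less than $\frac12$. We write $\theta_\alpha\colon\alpha^\perp\to H^2(S^{[k+1]},\ZZ)$ for the Mukai isometry.

\smallskip\noindent\emph{Step 1: cycles on the Hilbert scheme.}
Nonzero sections of $A^\vee$ have finite zero schemes, and $h^0(A^\vee)=2k+2$. So $\Hom(A,I_W)=0$ for general $W$, and the locus where this fails supports a determinantal divisor of class $\theta_\alpha(\delta)$.

As $\epsilon\to0$, the nef classes attached to $\sigma_\epsilon$ in \cite{BM} converge to a nonzero nef class in $\theta_\alpha(K\cap\alpha^\perp)\otimes\mathbb R$. This class is orthogonal to the determinantal divisor for the Beauville--Bogomolov--Fujiki form, hence to each of its components. The Picard rank is $2$, so all the components have class proportional to $\theta_\alpha(\delta)$.

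Let $Y\subset S^{[k+1]}$ be the open set of curvilinear $W$ with $\Hom(A,I_W)=0$. The non-curvilinear locus has codimension at least $2$. So the image of $H_2(Y,\ZZ)$ in $H_2(S^{[k+1]},\ZZ)$ is the annihilator of $\theta_\alpha(\delta)$. In particular there is $\beta\in H_2(Y,\ZZ)$ with $\int_\beta\theta_\alpha(x)=(x,z)$ for all $x\in\alpha^\perp$.

\smallskip\noindent\emph{Step 2: a family of stable extensions.}
For $W\in Y$ we have $\mathscr H^{-1}(DI_W)=\cO_S(-h)$ and $T_W:=\mathscr H^0(DI_W)\cong\cO_W$. The spaces
\[
\Hom(T_W,\cO_W)=\Ext^1(T_W,I_W)\subset\Ext^1(DI_W,I_W)
\]
have dimension $k+1$. They define a $\PP^k$-bundle $\pi\colon\Pi\to Y$ of nonsplit extensions $I_W\to E\to DI_W$. We claim that these are $\sigma_\epsilon$-stable for $\epsilon<1$.

If $E$ is not stable, it has a stable subobject $E'$ of phase at least $\frac12$ with $(v(E'),v)=n-1$. Then $\Hom(E',I_W)=0$, and $E'\to DI_W$ is injective. The cokernel $T$ is nonzero, since the extension does not split. It has phase $1$, and $|Z_\epsilon(T)|\le(1+\epsilon)/2<1$.

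A stable object of phase $1$ is either a skyscraper sheaf, for which $|Z_\epsilon|=1$, or the shift $G[1]$ of a slope-stable bundle. In the second case $v(G)=b\lambda+c\delta$ with $b+c>0$, and $|Z_\epsilon(G)|=b+\epsilon(b+c)$. The inequality $v(G)^2\ge-2$ gives either $b\ge1$ or $G=A$. So $T$ is a direct sum of copies of $A[1]$. But $\Hom(DI_W,A[1])=\Hom(A,I_W)=0$, which proves the claim.

We obtain a morphism $\Pi\to M$. It avoids $\Delta$, because $\RHom(A,I_W)$ and $\RHom(A,DI_W)$ vanish. For a general point of $\Pi$ the object $E$ has cohomology sheaves $\cO_S(-h)$ and $\cO_S$, so it is one of the objects parametrized by $\PP$. By openness of stability it lies in $\Sigma$. Hence $\Pi$ maps to $\Sigma\setminus\Delta$.

\smallskip\noindent\emph{Step 3: the Chern class.}
Let $x\in\Lambda_0$. By \eqref{eq:c1}, $V(x)$ has rank $0$ and rationally trivial $c_1$ on $\Sigma\setminus\Delta$. So $c_2(V(x))=-\ch_2(V(x))$, and this class does not change when the family is twisted by a line bundle.

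On $\Pi$ the family is an extension of $DI_W$ by $I_W\otimes\cO_\pi(1)$. Put $\eta=c_1(\cO_\pi(1))$. Since $(x,\alpha)=0$, we get
\[
c_2(V(x))\equiv\eta\cdot\pi^*\theta_\alpha(x)\pmod{\pi^*H^4(Y,\QQ)}.
\]
We take for $\zeta$ the image of $\eta^{k-1}\cap\pi^!\beta$.
\end{proof}

\begin{rema}\label{rem:spread}
The geometric generic point of the moduli space of polarized K3 surfaces of genus $n$ has Picard rank $1$. So $M$, $\tau$, $\Sigma$, $\Omega$, $U$, $A$, $\varphi$ and the strata $\Delta_m$ spread out over a dense Zariski open subset of a finite cover of this moduli space.

After shrinking, every fiber $M$ is a moduli space of objects in $\Db(S)$ with the properties in (C). Propositions~\ref{prop:special} and~\ref{prop:contraction} also hold for every fiber, since they rest on constructible conditions. Shrinking further, the pairs $(\Sigma,\Sigma\cap\Delta)$ form a topologically locally trivial family. Then \eqref{eq:classes}, \eqref{eq:c1} and Proposition~\ref{prop:cycles} hold for every fiber as well.

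Finally we remove the finitely many divisors where $h^\perp\subset\Pic(S)$ contains a nonzero class of square at least $-8$. Then $\sigma_\epsilon$ is defined for all $\epsilon>0$, and the only algebraic roots in $\Lambda_0$ are $\pm\delta$. We call the remaining polarized surfaces \emph{good}.
\end{rema}

\section{A smoothing by moduli spaces on K3 surfaces}\label{sec:smoothing}

The goal of this section is the following result.

\begin{prop}\label{prop:K3point}
There exist a pair $(X,\lambda)$ and a K3 surface $S'$ with the following properties.
\begin{enumerate}[{\rm(a)}]
\item $X$ is a fine moduli space of objects of nonzero rank in $\Db(S')$. The Mukai lattice of $S'$ is identified with $\Lambda$, so that these objects have Mukai vector $v$ and the polarization is $\theta(\lambda)$.
\item For a suitable universal family, $V\colon\Db(S')^{\mathrm{op}}\to\Db(F)$ is fully faithful, and the complexes \eqref{eq:acyclic} have no cohomology on $F$.
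\item The conclusion of Proposition~\ref{prop:cycles} holds with $F$ in place of $\Sigma\setminus\Delta$.
\end{enumerate}
\end{prop}

\subsection{Deforming moduli spaces}

We use Perry's version of Mukai's theorem \cite[Theorem~1.4]{Per}. It says that, in a family of $2$-Calabi--Yau categories over a variety $B$, the algebraic space of simple universally gluable objects of a given class is smooth over $B$, provided that the class remains Hodge.

\begin{lemm}\label{lem:deform}
Let $\cA_B$ be a family of K3 categories over a smooth pointed variety $(B,0)$. Let $M$ be a moduli space of objects in $\cA_0$ whose class remains Hodge over $B$. Assume that some ample line bundle on $M$ is the determinant line bundle of a class in $K_0(\cA_B)$.

Then, over an \'etale neighborhood of $0$, there is a smooth projective family $\cX\to B$ of moduli spaces of objects in the categories $\cA_b$, with central fiber $M$.
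\end{lemm}

\begin{proof}
Let $\mathfrak M\to B$ be the space of simple objects of the given class, which is smooth over $B$. Its formal completion along $M$ is a smooth formal deformation of $M$, and the ample line bundle extends to it.

By Grothendieck's existence theorem, this formal deformation is algebraizable, and so is its morphism to $\mathfrak M$ \cite{HR}. By Artin approximation we obtain, over an \'etale neighborhood of $0$, a smooth projective family $\cX$ and a morphism $\cX\to\mathfrak M$ which extends the inclusion of $M$. After shrinking $B$, this morphism is \'etale, and the negative $\Ext$ groups between the objects vanish.

The locus in $\cX\times_B\cX$ where $\Hom(E,E')\ne0$ is a determinantal subscheme which contains the diagonal. Over $0$ it equals the diagonal as a scheme, because the Kodaira--Spencer map is injective. The diagonal is flat over $B$, so the two agree near $0$. In particular $\cX\to\mathfrak M$ is an open immersion.
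\end{proof}

\subsection{The choice of the surface}

\begin{lemm}\label{lem:lattice}
There is a good surface $(S,h)$ of Picard rank at least $3$ with an algebraic class $\nu\in\Lambda$ such that
\[
\nu^2=(\nu,\delta)=0,\qquad(\nu,\lambda)=1,\qquad\gcd\big((\nu,v),n-1\big)=1,
\]
and such that $N:=K\oplus\ZZ\nu$ is primitive in $\Lambda$.
\end{lemm}

\begin{proof}
Let $m$ be an integer with $2m-1$ prime to $n-1$. Define the abstract lattice $N_m=K\oplus\ZZ\nu$ by
\[
\nu^2=0,\qquad(\nu,\lambda)=1,\qquad(\nu,\alpha)=m .
\]
Then $(\nu,v)=2m-1$. The lattice $N_m$ is the orthogonal sum of the hyperbolic plane $\langle\nu,\lambda\rangle$ and of $\langle2(m^2-m+k)\rangle$.

The orthogonal sum $N_m\oplus\ZZ\delta$ embeds primitively in $\Lambda$. Primitive embeddings of $K\oplus\ZZ\delta$ in $\Lambda$ are unique up to isometry \cite[Theorem~1.14.4]{Nik}, so we may assume that the given one is extended.

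The orthogonal complement of $K$ in $N_m$ is spanned by a primitive class in $H^2(S,\ZZ)_\prim$, whose square tends to $-\infty$ with $m$. These classes define infinitely many distinct divisors in the moduli space of polarized K3 surfaces. So one of these divisors contains good surfaces. In it, the surfaces of Picard rank at least $3$ are dense.
\end{proof}

Fix such a surface $S$.

\begin{lemm}\label{lem:equivalence}
There are a K3 surface $S_0$, a smooth rational curve $C\subset S_0$, a big and nef line bundle $P$ on $S_0$, and an equivalence $\Theta\colon\Db(S)\to\Db(S_0)$ such that:
\begin{itemize}
\item $C$ is the only curve orthogonal to $P$;
\item $\Theta(A)$ is a shift of $\cO_C(-1)$;
\item $\Theta(N)=H^0(S_0,\ZZ)\oplus\ZZ c_1(P)\oplus H^4(S_0,\ZZ)$, and $\Theta(\nu)$ is the class of a point up to sign.
\end{itemize}
\end{lemm}

\begin{proof}
Let $Z_0=\lim_{\epsilon\to0}Z_\epsilon$. Its kernel in the algebraic Mukai lattice is negative definite, with roots $\pm\delta$. So there is a small ball around $Z_0$ in which $|Z(x)|>|Z(\delta)|$ for every algebraic class $x\notin\ZZ\delta$ with $x^2\ge-2$.

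By \cite[Theorem~1.1]{Bri}, any path in this ball which starts at $Z_\epsilon$ and avoids $Z(\delta)=0$ lifts to a path of stability conditions starting at $\sigma_\epsilon$. The bundle $A$ is $\sigma_\epsilon$-stable, being slope-stable of the same slope as $-h/2$. It stays stable along the path, because no stable object has smaller mass.

We can therefore reach a stability condition $\sigma$ for which $A$ is stable, $Z(\delta)/Z(\nu)$ is real, and $Z$ is very general with this property. Let $S_0$ be the moduli space of objects of class $\nu$ in a chamber adjacent to $\sigma$. It is a K3 surface, and it is fine because $(\nu,\lambda)=1$. The resulting equivalence $\Theta$ takes $\sigma$ to the closure of the geometric chamber of $S_0$ \cite[\S7]{BM}.

A shift of $\Theta(A)$ is stable of the same phase as the skyscraper sheaves, and $\chi(\Theta(A),\cO_x)=0$. If this shift were not a stable factor of any $\cO_x$, it would be orthogonal to all of them, hence zero. So $\Theta(\sigma)$ is a general boundary point of the geometric chamber.

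All the classes aligned with $\nu$ lie in $\QQ\nu\oplus\QQ\delta$, so they have rank $0$ on $S_0$. By the classification of boundary points in \cite[Theorem~12.1]{Bri}, the stable factors of the destabilized skyscraper sheaves are $\cO_C(j+1)$ and $\cO_C(j)[1]$, for a smooth rational curve $C$ and some $j$. So $\Theta(A)$ is a shift of a line bundle on $C$.

Compose $\Theta$ with a twist by a line bundle, so that it maps $\langle\nu,\lambda\rangle$ onto $H^0\oplus H^4$. Then $\delta\perp N$ forces the line bundle on $C$ to be $\cO_C(-1)$.

Let $c_1(P)$ be the generator of $\Theta(N)\cap H^2(S_0)$ in the positive cone. The only roots of $\Pic(S_0)$ orthogonal to it are $\pm[C]$. The stability condition $\Theta(\sigma)$ determines a nef class $\omega$. The central charge $Z_0$ is defined by a vector of $N\otimes\CC$. So, if the ball is small, the ray of $\omega$ is close to that of $c_1(P)$. Root hyperplanes are locally finite in the positive cone, and it follows that $P$ is nef.
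\end{proof}

\subsection{Proof of Proposition~\ref{prop:K3point}}

We identify $\Db(S)$ with $\Db(S_0)$ by means of $\Theta$. Choose an algebraic class $\xi\in N^\perp$ with $(\xi,\delta)\ne0$ and $\xi\notin\QQ\delta$. For suitable signs and $m\gg0$, the class $mP\pm\xi$ is ample on $S_0$, and $\theta(m\lambda\pm\xi)$ is ample on $M$.

Let $\cS\to B$ be a projective deformation of $S_0$ over a smooth pointed curve, along which $P$ and $\xi$ remain algebraic but $\delta$ does not. Then $P$ is ample on the general fiber. After replacing $P$ by a power, we may assume that it is very ample there.

By Lemma~\ref{lem:deform}, $M$ deforms to a family $\cX\to B$ of moduli spaces of objects on the surfaces $S_t$. Proposition~\ref{prop:contraction} applies to this family. The objects have rank $\pm(\nu,v)\ne0$.

\subsubsection*{The universal family}
Since $(\alpha,v)=n-1$, there is $x_0\in N$ with $(x_0,v)=1$. Tensor a twisted universal family with $\det V(x_0)$. This gives an untwisted universal family $\cU$ on $\cS\times_B\cX$ for which $\det V(x_0)$ is trivial.

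On $\Sigma$, the family $\cU$ differs from the normalized family by a line bundle. By \eqref{eq:c1}, applied to $x_0$, this line bundle is proportional to $L$. It is a power of $L$, because $L$ is primitive in $\Pic(\Sigma)$. After twisting $\cU$ by a power of $L$, we may assume that $\cU|_\Sigma$ is normalized. Put
\[
V_i:=V(P^i)\in\Db(\cX),\qquad i=0,1,2 .
\]

\begin{lemm}\label{lem:descent}
The complexes $\ov V_i:=R\varphi_*V_i$ on $\ov\cX$ are perfect, and $V_i\cong\varphi^*\ov V_i$.
\end{lemm}

\begin{proof}
Let $G\cong\Gr(m,2m)$ be a reduced fiber of $\varphi$. By (C), $\cU|_G$ is an extension of $E'\boxtimes\cO_G(l)$ by the box product of $A$ with a vector bundle.

We have $(x_0,\delta)=0$, and $\det V(x_0)$ is trivial on $G$. This gives $l=0$. Moreover $\RHom(P^i,\cO_C(-1))=0$. Hence $V_i|_G=\RHom(P^i,E')\otimes\cO_G$ is a direct sum of shifts of $\cO_G$.

The stratum $\Delta_m$ is coisotropic, and $G$ is one of its leaves. So the conormal bundle of $G$ in $\cX$ is an iterated extension of $T_G$ and trivial bundles. Let $I$ be the ideal sheaf of $G$. By Bott's theorem, $H^{>0}(G,I^j/I^{j+1})=0$ for all $j$.

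Let $b$ be the top degree of $V_i|_G$. Then $H^{b+1}(V_i\otimes I^j/I^{j+1})=0$ for all $j$. By the theorem on formal functions, every element of $H^b(V_i|_G)$ lifts to a section of $R^b\varphi_*V_i$ near $\varphi(G)$. Lifting a basis gives a map $\cO^{\oplus s}[-b]\to V_i$. The restriction of its cone to $G$ is again a sum of shifts of $\cO_G$, with fewer terms.

Repeating this, we reach a complex which vanishes on $G$, and hence near $G$. So, locally over $\ov\cX$, the complex $V_i$ is an iterated extension of shifts of $\cO_\cX$. Since $R\varphi_*\cO_\cX=\cO_{\ov\cX}$, the lemma follows.
\end{proof}

\subsubsection*{Semicontinuity}
Let $f\colon\ov\cX\to B$ be the projection, and let $\ov\cG$ be a perfect complex on $\ov\cX$. By Proposition~\ref{prop:contraction}(c), the perfect complex $Rf_*(\ov\cG\otimes\cR)$ has fiber $\RG(F_t,\ov\cG)$ at $t\ne0$, and fiber $\RG(\Sigma,\varphi^*\ov\cG)$ at $0$.

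By Lemma~\ref{lem:descent}, the functor $V$ induces morphisms of perfect complexes on $B$
\[
\RHom_{\cS/B}(P^j,P^i)\longrightarrow Rf_*(\ov V_i^\vee\otimes\ov V_j\otimes\cR).
\]
They are isomorphisms at $0$ by Proposition~\ref{prop:special}, and hence near $0$. In the same way, the complexes \eqref{eq:acyclic} with $x,y\in\{\cO,P,P^2\}$ are acyclic on $F_t$ for $t$ near $0$.

For general $t$, the line bundles $\cO,P,P^2$ classically generate $\Db(S_t)$ \cite[Theorem~4]{Orl}. So (a) and (b) hold for $S'=S_t$ and $X=X_t$.

Finally, the cycles of Proposition~\ref{prop:cycles} are compact, and lie in the locus where $\cY\to B$ is smooth. They move to $F_t$ for small $t$, and finitely many of them suffice by linearity. The classes $V(x)$ are defined on all of $\cX$ over a disc, so (c) follows. \qed

\section{Proof of the K3 category result}\label{sec:category}

Let $X$, $F$ and $S'$ be as in Proposition~\ref{prop:K3point}, and let $U$ be the universal family. Let $\cA\subset\Db(F)$ be the image of $V$. It is admissible, and it is the image of the fully faithful Fourier--Mukai functor $\Phi\colon x\mapsto V(x^\vee)$ with kernel $U|_F$.

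\subsection{Deformations of $F$}

We compute cohomology on $F$ by transporting Hochschild cohomology along $\Phi$. The same device is used for Hilbert squares in \cite{BFR}.

\begin{prop}\label{prop:def}
We have $H^0(F,T_F)=0$ and $b_2(F)=h^{3,1}(F)=1$. The map $\Def(X,\lambda)\to\Def(F)$ is an isomorphism.
\end{prop}

\begin{proof}
The functor $\mathrm{id}\times\Phi$ is fully faithful, and takes the structure sheaf of the diagonal of $S'$ to $U|_F$. So $\Ext^*_{S'\times F}(U,U)\cong\HH^*(S')$, which has dimensions $1,0,22,0,1$.

The relative $\Ext$ sheaves of $U$ over $F$ are $\cO_F$, $T_X|_F$ and $\cO_F$, in degrees $0,1,2$. Since $F$ is Fano, $H^{>0}(\cO_F)=0$. The edge map $\HH^2(S')\to H^0(\cO_F)$ is surjective on the summand $H^2(\cO_{S'})$, because the objects have nonzero rank. So the local-to-global spectral sequence degenerates, and
\[
h^0(T_X|_F)=0,\qquad h^1(T_X|_F)=21,\qquad h^3(T_X|_F)=1 .
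\]

The isomorphism with $\HH^*(S')$ factors through $\Ext^*_{S'\times X}(U,U)$, compatibly with the spectral sequences and the edge maps. It follows that $H^1(X,T_X)\to H^1(F,T_X|_F)$ is surjective. Both spaces have dimension $21$, so it is bijective.

Since $F$ is Lagrangian, the eigenbundles of $\tau$ give $T_X|_F=T_F\oplus\Omega_F$. The invariant part of $H^1(X,T_X)$ is the tangent space to $\Def(X,\lambda)$, of dimension $20$. It maps isomorphically onto $H^1(T_F)$, and therefore $h^1(\Omega_F)=1$.

By Nakano vanishing, $H^i(T_F)=0$ for $i\ge2$. So $\Def(F)$ is smooth, and $h^3(\Omega_F)=1$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:category}}

Let $(B,0)$ be an \'etale chart of the moduli stack at $(X,\lambda)$. Let $\cX\to B$ be the universal family, and let $\cF\subset\cX$ be the family of negative components. We freely replace $B$ by \'etale neighborhoods of $0$. The image of $B$ is Zariski open and dense, so it suffices to prove the theorem for the points of $B$. Part (c) is an open condition, and so follows from Proposition~\ref{prop:def}.

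\subsubsection*{The decomposition}
We have $\omega_F=\cO_F(-3)$. The acyclicity of \eqref{eq:acyclic} and Serre duality show that the following complexes are acyclic, for all $G,G'\in\cA$:
\[
G(-i)\ \ (i=0,1,2),\qquad G^\vee(-i)\ \ (i=1,2),\qquad G^\vee\otimes G'(-i)\ \ (i=1,2).
\]
Together with Kodaira vanishing for $\cO_F(-1)$ and $\cO_F(-2)$, this gives \eqref{eq:sod} at $0$.

In a smooth projective family, a semiorthogonal decomposition of one fiber extends over an \'etale neighborhood \cite{BOR}. So $\cA$ extends to a $B$-linear admissible subcategory $\cA_B\subset\Db(\cF)$. The vanishings above can be tested on a generator, so they persist near $0$.

Natural transformations from $[2]$ to the Serre functor form a Hochschild homology group. Hochschild homology is locally free in the family and commutes with base change \cite[\S3]{Per}. So the isomorphism at $0$ extends, and it remains an isomorphism nearby. Thus each $\cA_b$ is a K3 category. This proves (a).

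\subsubsection*{The moduli space}
For $x\in X$, let $E_x\in\Db(S')$ be the corresponding object. The objects $\cE_x:=V(E_x)=\Phi(E_x^\vee)$ make $X$ a moduli space of objects in $\cA$. Let $\pr$ be the right adjoint of $\cA_B\subset\Db(\cF)$. By Serre duality on $S'$, we have $\pr(\cO_y)=\cE_y[2]$ for $y\in F$. In particular the class $V(v)$ remains algebraic over $B$.

Consider also the class $c:=(1-[\cO_F(-1)])^{n-1}$. The Euler pairings of $V(x)$ with $\pr(\cO_y)$ and with $\pr(c)$ compute the rank and the degree of $V(x)$. Both vanish for $x\in\Lambda_0$, because then $\theta(x)$ is anti-invariant under $\tau$. They are linearly independent on $K$. Hence $\pr(\cO_y)$ and $\pr(c)$ span $V(K)\otimes\QQ$.

Consequently a power of $L$ is the determinant line bundle of a class in $K_0(\cA_B)$. Lemma~\ref{lem:deform} now gives a polarized deformation $\cX'\to B$ of $(X,\lambda)$ whose fibers are moduli spaces of objects in $\cA_b$.

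The objects $\pr(\cO_y)[-2]$ define a morphism $\cF\to\cX'$. Over $0$ it is the inclusion $F\subset X$, so it is a closed embedding near $0$. Since $H^0(N_{F/X})=H^0(\Omega_F)=0$, the submanifold $F$ has at most one deformation in $\cX'$. So $\cF$ is the family of negative components of $\cX'$.

Thus $\cX$ and $\cX'$ induce the same deformation of $F$. By Proposition~\ref{prop:def} they are isomorphic near $0$, compatibly with the embeddings of $\cF$. Isomorphism schemes of polarized HK manifolds are finite and unramified, so this holds over an \'etale neighborhood.

Finally, let $x\in X_b\setminus F_b$ and $y\in F_b$. Then
\[
\RHom(\cE_x,\cO_y)=\RHom(\cE_x,\cE_y)[2]=\Ext^1(\cE_x,\cE_y)[1],
\]
and this space has dimension $v^2=2n-2$. So $\cE_x[1]$ is a vector bundle of rank $2n-2$. This proves (b). \qed

\section{Proof of the Torelli theorem}\label{sec:torelli}

In this section $H^4(F,\ZZ)$ is taken modulo torsion. We use the pair of Proposition~\ref{prop:K3point} as a base point of the moduli stack. At this point $\theta$ identifies $\Lambda_0$ with $H^2(X,\ZZ)_\prim$. For $x\in\Lambda_0$, the class $V(x)$ has rank $0$ and trivial $c_1$ on $F$. So we have a homomorphism
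\[
\gamma\colon\Lambda_0\to H^4(F,\ZZ),\qquad\gamma(x):=c_2(V(x))=-\ch_2(V(x)).
\]
For any other pair, choose a path from the base point. Parallel transport along it identifies $\Lambda_0$ with $H^2(X,\ZZ)_\prim$, and defines $\gamma$. The equalities $b_2(F)=h^{3,1}(F)=1$ hold for every pair, by deformation invariance.

We use the following results from \cite[Theorem~1.3, Proposition~1.9 and Lemma~9.2]{Mar}.
\begin{itemize}
\item An orientation-preserving isometry of $H^2(X,\ZZ)$ which acts trivially on the discriminant group is a monodromy operator.
\item A monodromy operator which fixes $\lambda$ is induced by a loop in the moduli stack of polarized manifolds.
\item A parallel transport operator which is a Hodge isometry, and takes an ample class to an ample class, is induced by an isomorphism.
\end{itemize}

\subsection{The Hodge structure of $F$}

\begin{prop}\label{prop:hodge}
For every $(X,\lambda)$, the map $\gamma\colon H^2(X,\ZZ)_\prim(-1)\to H^4(F,\ZZ)$ is an injective morphism of Hodge structures with primitive image.
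\end{prop}

\begin{proof}
Let $b\in B$ be near $0$, in the notation of Section~\ref{sec:category}. The topological K-group of $\cA_b$ is a Hodge structure, in which $V(K)$ consists of Hodge classes. So $V(\Lambda_0)$ is a Hodge substructure.

It maps to $H^4(F_b,\QQ)$ by $-\ch_2$. It also maps to $H^2(X_b,\QQ)$, by the Mukai homomorphism of a quasi-universal family of the objects $\cE_x$. Both maps are morphisms of Hodge structures up to Tate twists, and both are flat in $b$. At $0$ they are $\gamma$ and $\theta$. Hence $\gamma$ is a morphism of Hodge structures near the base point. By analytic continuation, it is one everywhere.

Injectivity and primitivity can be checked at the base point. Put
\[
\Lambda':=\{x\in\Lambda_0\otimes\QQ:\ \gamma(x)\in H^4(F,\ZZ)\}.
\]
If $x\in\Lambda'$, then $(x,z)\in\ZZ$ for all $z\in\delta^\perp$, by Proposition~\ref{prop:K3point}(c). Since $\Lambda$ is unimodular, this gives
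\begin{equation}\label{eq:saturation}
\Lambda'\subset\Lambda_0+\QQ\delta .
\end{equation}
In particular $\gamma\ne0$.

For a very general pair, the Hodge structure $\Lambda_0\otimes\QQ$ is irreducible, with endomorphism algebra $\QQ$. So $\gamma$ is injective and $\Lambda'$ is a lattice. Since $h^{3,1}(F)=1$, the morphism $\gamma$ is unique up to a rational scalar. So any monodromy operator $g$ satisfies $g\Lambda'=c\Lambda'$ for some $c\in\QQ$. As $\det g=\pm1$, we get $g\Lambda'=\Lambda'$.

Choose $y\in H^2(S,\ZZ)$ with $y\cdot h=n-1$ and $y^2=2k-2$. Then $\delta':=(-1,y,-k)$ is a root of $\Lambda_0$, and $(\delta,\delta')=1$. The reflection in $\delta'$ is a polarized monodromy operator, and it sends $\delta$ to $\delta+\delta'$. So \eqref{eq:saturation} also gives
\[
\Lambda'\subset\Lambda_0+\QQ(\delta+\delta').
\]
The lattice $\langle\delta,\delta'\rangle$ has discriminant $3$, so it is primitive. The two inclusions together give $\Lambda'=\Lambda_0$.
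\end{proof}

The Hodge structure on $\Lambda_0$ does not in general determine $X$, because one also needs a generator of the discriminant group. The next lemma reads this generator from $F$.

\begin{lemm}\label{lem:glue}
There are a generator $\ov w$ of $\Lambda_0^*/\Lambda_0$ and a number $c\in\QQ$ such that, for every pair and every path,
\[
\gamma(\ov w)+\tfrac1{n-1}\ch_2(T_F)+c\,c_1(F)^2\ \in\ H^4(F,\ZZ).
\]
\end{lemm}

\begin{proof}
The statement is invariant under parallel transport, so we work at the base point. Write
\[
\ch(U|_F)\sqrt{\mathrm{td}_{S'}}=v+u_1+u_2+\cdots,\qquad u_i\in\Lambda\otimes H^{2i}(F,\QQ).
\]
The relative $\RHom(U,U)$ has class $2-[T_X|_F]$. So Grothendieck--Riemann--Roch gives
\[
2\ch_2(T_F)=\ch_2(T_X|_F)=2(v,u_2)-(u_1,u_1).
\]
Since $b_2(F)=1$, we obtain
\[
\ch_2(V(v))=-(v,u_2)\equiv-\ch_2(T_F)\pmod{\QQ\,c_1(F)^2}.
\]

The lattice $K$ is primitive in the unimodular lattice $\Lambda$. So there is $w\in\Lambda$ with $(w,\lambda)=0$ and $(w,\alpha)=1$. Its projection to $K\otimes\QQ$ is $v/(n-1)$, which generates $K^*/K$. Hence $\ov w:=w-v/(n-1)$ generates $\Lambda_0^*/\Lambda_0$. The integral class
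\[
c_2(V(w))=\tfrac12c_1(V(w))^2-\ch_2(V(\ov w))-\tfrac1{n-1}\ch_2(V(v))
\]
has the required form.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:torelli}}

An isomorphism of polarized manifolds commutes with the involutions and respects the linearizations. So it identifies the negative components. We prove the converse.

Let $Q\subset\PP(\Lambda_0\otimes\CC)$ be the period quadric. We first show that $\gamma(Q)\subset\PP(H^4(F,\CC))$ depends only on the variety $F$, for every pair $(X,\lambda)$.

Since $F$ is Fano, its Kuranishi space $\Def(F)$ is smooth. Let $Q'$ be the Zariski closure of the set of lines $H^{3,1}(F_b)$, for $b\in\Def(F)$. By Proposition~\ref{prop:hodge} and the local Torelli theorem for $X$, we have $\gamma(Q)\subset Q'$.

For the opposite inclusion, choose a small deformation $(X_t,\lambda)$ which satisfies Theorem~\ref{thm:category}(c). Let $b_0\in\Def(F)$ be the corresponding point. Near $b_0$, the Kuranishi family of $F$ is a deformation of $F(X_t,\lambda)$, so it is induced from $\Def(X_t,\lambda)$. Hence $H^{3,1}(F_b)\in\gamma(Q)$ for $b$ near $b_0$. By analytic continuation this holds for all $b$. Thus $\gamma(Q)=Q'$.

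Now let $f\colon F(X,\lambda)\to F(X',\lambda')$ be an isomorphism. Choose paths for the two pairs, and let $\gamma,\gamma'$ be the resulting embeddings. We have just seen that $f^*\gamma'(Q)=\gamma(Q)$. Taking linear spans and using primitivity, we get $f^*\gamma'(\Lambda_0)=\gamma(\Lambda_0)$.

So $g:=\gamma^{-1}f^*\gamma'$ is an automorphism of the group $\Lambda_0$ which preserves $Q$. It multiplies the quadratic form by a rational number. This number is $1$, because $\det g=\pm1$ and the signature is $(2,20)$.

The isometry $g$ takes the period of $X'$ to the period of $X$. The two periods lie in the same component of the period domain, so $g$ preserves the orientation of positive planes.

The map $f^*$ preserves Chern classes. So Lemma~\ref{lem:glue} shows that $\gamma(g\ov w-\ov w)$ is integral. By primitivity, $g\ov w-\ov w\in\Lambda_0$. Thus $g$ acts trivially on $\Lambda_0^*/\Lambda_0$, and it extends to an isometry of $\Lambda$ which is the identity on $K$.

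The restriction of this extension to $v^\perp$ preserves the orientation, fixes $\lambda$, and acts trivially on the discriminant group. It is therefore a monodromy operator. Composing it with the transports along the two paths, we obtain a parallel transport operator
\[
H^2(X',\ZZ)\to H^2(X,\ZZ)
\]
which is a Hodge isometry and takes $\lambda'$ to $\lambda$. It is induced by an isomorphism $(X,\lambda)\cong(X',\lambda')$. \qed

\begin{thebibliography}{FMOS26}

\bibitem[AT14]{AT} Addington, N., Thomas, R., Hodge theory and derived categories of cubic fourfolds, {\it Duke Math. J.} {\bf 163} (2014), 1885--1927.

\bibitem[Ara24]{Ara} Aravena, A., Fano visitor problem for K3 surfaces, eprint {\tt arXiv:2410.06436}.

\bibitem[BM14]{BM} Bayer, A., Macr\`i, E., Projectivity and birational geometry of Bridgeland moduli spaces, {\it J. Amer. Math. Soc.} {\bf 27} (2014), 707--752.

\bibitem[BFR19]{BFR} Belmans, P., Fu, L., Raedschelders, T., Hilbert squares: derived categories and deformations, {\it Selecta Math.} {\bf 25} (2019), no.~37.

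\bibitem[BOR20]{BOR} Belmans, P., Okawa, S., Ricolfi, A., Moduli spaces of semiorthogonal decompositions in families, with an appendix coauthored with W.~Lowen, eprint {\tt arXiv:2002.03303}.

\bibitem[BO95]{BO} Bondal, A., Orlov, D., Semiorthogonal decomposition for algebraic varieties, eprint {\tt alg-geom/9506012}.

\bibitem[Bri08]{Bri} Bridgeland, T., Stability conditions on K3 surfaces, {\it Duke Math. J.} {\bf 141} (2008), 241--291.

\bibitem[FMOS22]{FMOS1} Flapan, L., Macr\`i, E., O'Grady, K., Sacc\`a, G., The geometry of antisymplectic involutions, I, {\it Math. Z.} {\bf 300} (2022), 3457--3495.

\bibitem[FMOS26]{FMOS2} Flapan, L., Macr\`i, E., O'Grady, K., Sacc\`a, G., The geometry of antisymplectic involutions, II, {\it J. \'Ec. polytech. Math.} {\bf 13} (2026), 809--851.

\bibitem[SGA2]{SGA2} Grothendieck, A., {\it Cohomologie locale des faisceaux coh\'erents et th\'eor\`emes de Lefschetz locaux et globaux}, North-Holland, Amsterdam, 1968.

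\bibitem[HR19]{HR} Hall, J., Rydh, D., Coherent Tannaka duality and algebraicity of Hom-stacks, {\it Algebra Number Theory} {\bf 13} (2019), 1633--1675.

\bibitem[HL15]{HL} Halpern-Leistner, D., The derived category of a GIT quotient, {\it J. Amer. Math. Soc.} {\bf 28} (2015), 871--912.

\bibitem[Kuz10]{Kuz} Kuznetsov, A., Derived categories of cubic fourfolds, in {\it Cohomological and geometric approaches to rationality problems}, 219--243, Progr. Math. {\bf 282}, Birkh\"auser, 2010.

\bibitem[LLSvS17]{LLSvS} Lehn, C., Lehn, M., Sorger, C., van Straten, D., Twisted cubics on cubic fourfolds, {\it J. Reine Angew. Math.} {\bf 731} (2017), 87--128.

\bibitem[LPZ23]{LPZ} Li, C., Pertusi, L., Zhao, X., Twisted cubics on cubic fourfolds and stability conditions, {\it Algebr. Geom.} {\bf 10} (2023), 620--642.

\bibitem[Mar11]{Mar} Markman, E., A survey of Torelli and monodromy results for holomorphic-symplectic varieties, in {\it Complex and differential geometry}, 257--322, Springer Proc. Math. {\bf 8}, 2011.

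\bibitem[Nik80]{Nik} Nikulin, V., Integral symmetric bilinear forms and some of their applications, {\it Math. USSR Izv.} {\bf 14} (1980), 103--167.

\bibitem[Orl09]{Orl} Orlov, D., Remarks on generators and dimensions of triangulated categories, {\it Mosc. Math. J.} {\bf 9} (2009), 153--159.

\bibitem[Per22]{Per} Perry, A., The integral Hodge conjecture for two-dimensional Calabi--Yau categories, {\it Compos. Math.} {\bf 158} (2022), 287--333.

\bibitem[Tha94]{Tha} Thaddeus, M., Stable pairs, linear systems and the Verlinde formula, {\it Invent. Math.} {\bf 117} (1994), 317--353.

\bibitem[Zul25]{Zul} Zuliani, V., Hodge numbers of a Fano eightfold of K3 type, eprint {\tt arXiv:2512.14249}.

\end{thebibliography}
\end{document}
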